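\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Div}{\operatorname{div}}
\DeclareMathOperator*{\esup}{ess\,sup}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Navier--Stokes equations in arbitrary critical spaces]{Type I estimates and partial regularity for weak solutions of the Navier--Stokes equations in arbitrary critical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q30, 76D03, 76D05; Secondary: 35B65}
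\keywords{Navier--Stokes equations, Type I singularities, critical spaces, energy equality, partial regularity}

\begin{abstract}
We consider weak solutions of the Navier--Stokes equations in dimension $d\ge3$ whose mean values over parabolic cylinders of radius $r$ are $O(1/r)$. Every translation and scale invariant space-time bound implies this condition. We show that such a solution has bounded scaled energies and satisfies the local energy equality, even if the viscosity is only measurable. Neither smallness nor an energy inequality is assumed. For constant viscosity, the singular set has parabolic Minkowski dimension strictly less than $d-2$. In particular, a weak solution in any critical space obeys the energy equality, and in three dimensions its singular set has dimension strictly below the Caffarelli--Kohn--Nirenberg bound.
\end{abstract}
\maketitle

\section{Introduction and main results}

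This paper is about weak solutions of the system
\begin{equation}\label{eq}
u_t-D_i(a_{ij}D_ju)+(u\cdot\nabla)u+\nabla p=0,\quad \Div u=0
\end{equation}
that obey a scale invariant bound of arbitrary size. Here $d\ge3$, $u(t,x)\in\bR^d$ is the velocity, and $p$ is the pressure. The viscosity coefficients $a_{ij}(t,x)$ are measurable and, for some $\nu\in(0,1]$,
\begin{equation}\label{ell}
\nu|\xi|^2\le a_{ij}\xi_i\xi_j,\quad |a_{ij}|\le\nu^{-1}.
\end{equation}
The main case is $a_{ij}=\delta_{ij}$, that is, the Navier--Stokes equations
\begin{equation}\label{NS}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \Div u=0.
\end{equation}

Our starting point is a theorem of Dong and Phan \cite{DP}. They associate with $u$ the stream matrix $(d_{ij})$, given at each time by
\begin{equation}\label{stream}
\Delta d_{ij}=D_ju_i-D_iu_j\quad\text{in } B_1,\qquad d_{ij}=0\quad\text{on }\partial B_1 .
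\end{equation}
They prove that a Leray--Hopf solution of \eqref{NS} is smooth if the spatial oscillation of $d_{ij}$ has small $L_{\alpha}$-mean on all small cylinders, for some $\alpha>2(d+2)/(d+4)$. Regularity in the weak Serrin classes and in certain Morrey classes follows when the norm is small.

We ask what remains true when the norm is only finite. Smoothness should not be expected, since Alp\"oge and Buckmaster have announced a discretely self-similar Type I singularity for \eqref{NS}; see \cite[Section 1.3]{LR26}. Three questions remain. Does a weak scale invariant bound force the scaled energies to be bounded? Does it force the energy equality? Does it make the singular set smaller than general partial regularity theory allows? Theorems \ref{thm1} and \ref{thm3} answer all three affirmatively, in every dimension and under the weakest bound of this kind.

We first fix the notation. For $z_0=(t_0,x_0)$, let $Q_r(z_0)=(t_0-r^2,t_0]\times B_r(x_0)$, and omit the center when it is the origin. We write $(f)_Q$ for the average of $f$ over $Q$, and $[f]_B(t)$ for the average of $f(t,\cdot)$ over a ball $B$. The symbol $D$ denotes spatial derivatives, and $L_{s,q}$ means $L_s$ in time with values in $L_q$. A \emph{weak solution} of \eqref{eq} in $Q_1$ is a vector field $u\in L_{\infty,2}(Q_1)$ with $Du\in L_2(Q_1)$ and $\Div u=0$ such that
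\[
\int_{Q_1}\big(u\cdot\phi_t+F_{ik}D_i\phi_k\big)\,dx\,dt=0,\qquad F_{ik}=u_iu_k-a_{ij}D_ju_k,
\]
for every smooth divergence-free $\phi$ compactly supported in the interior of $Q_1$. Weak solutions in $(0,T]\times\bR^d$ are defined in the same way. This definition involves no pressure and no energy inequality. We use the scale invariant quantities
\begin{gather*}
A(z_0,r)=\esup_{t_0-r^2<t<t_0}r^2\,[|u|^2]_{B_r(x_0)}(t),\\
E(z_0,r)=r^4(|Du|^2)_{Q_r(z_0)},\qquad H(z_0,r)=r^4(|u|^4)_{Q_r(z_0)}.
\end{gather*}

Let $\chi$ be a measurable function on $Q_1$ with $0\le\chi\le2$ and $(\chi)_{Q_1}=1$, and set
\[
\langle u\rangle_{z_0,r}=\fint_{Q_1}u(t_0+r^2s,x_0+ry)\chi(s,y)\,dy\,ds .
\]
The choice $\chi\equiv1$ gives the ordinary mean value $(u)_{Q_r(z_0)}$. One may also take $\chi$ smooth and compactly supported.

\begin{assumption}[$K$]\label{as}
For a given $K\ge1$, there are $R_0\in(0,1)$ and a function $\chi$ as above such that
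\[
|\langle u\rangle_{z_0,r}|\le K/r\quad\text{whenever } Q_r(z_0)\subset Q_1\text{ and } r\le R_0 .
\]
\end{assumption}

The absolute value stands outside the average, so cancellation in both space and time is allowed. Our first theorem turns this condition into bounds for the scaled energies.

\begin{theorem}\label{thm1}
Suppose that \eqref{ell} holds, and let $u$ be a weak solution of \eqref{eq} in $Q_1$ satisfying Assumption \ref{as} $(K)$. Let $R\in(0,1)$.

(i) With $N=N(d,\nu,K,R,R_0)$, we have
\begin{equation}\label{L4}
\norm{u}_{L_4(Q_R)}^2\le N\Big[\norm{Du}_{L_2(Q_1)}+\big(1+\norm{u}_{L_{\infty,2}(Q_1)}\big)\norm{u}_{L_2(Q_1)}\Big].
\end{equation}

(ii) There is $r_0>0$, depending only on $d,\nu,K,R,R_0$ and the norms on the right-hand side of \eqref{L4}, such that
\[
A(z_0,r)+E(z_0,r)+H(z_0,r)\le N(d,\nu,K)\quad\text{for all } z_0\in Q_R,\ r\le r_0 .
\]

(iii) If \eqref{eq} holds in the sense of distributions with some $p\in L_{4/3}(Q_1)$, then so does the local energy equality
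\[
\partial_t\tfrac12|u|^2+\Div\big((\tfrac12|u|^2+p)u\big)-D_i(a_{ij}D_ju\cdot u)+a_{ij}D_ju\cdot D_iu=0 .
\]
\end{theorem}

As a result, several conditions of seemingly different strength coincide. Let us call a quantity depending on $(z_0,r)$ \emph{locally bounded} if, for each $R<1$, it is bounded over all cylinders $Q_r(z_0)\subset Q_R$.

\begin{theorem}\label{thm2}
Suppose that \eqref{ell} holds, and let $u$ be a weak solution of \eqref{eq} in $Q_1$. Let $\alpha\in[1,\infty)$ and $q\in[1,4]$. If one of the following quantities is locally bounded, then all of them are:
\begin{enumerate}
\item[(a)] $r|\langle u\rangle_{z_0,r}|$;
\item[(b)] $\sum_{i,j}\big(|d_{ij}-[d_{ij}]_{B_r(x_0)}|^\alpha\big)_{Q_r(z_0)}$;
\item[(c)] $\sum_{i,j}\esup_{t_0-r^2<t<t_0}\fint_{B_r(x_0)}|d_{ij}-[d_{ij}]_{B_r(x_0)}|\,dx$;
\item[(d)] $r^q(|u|^q)_{Q_r(z_0)}$;
\item[(e)] $A(z_0,r)$;
\item[(f)] $E(z_0,r)$.
\end{enumerate}
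\end{theorem}

Quantity (b) is the one that is assumed to be small in \cite{DP}.

We now turn to \eqref{NS}. A point of $Q_1$ is \emph{regular} if $u$ is essentially bounded in a neighborhood of it relative to $Q_1$. By Serrin's theorem, all spatial derivatives of $u$ are bounded near such a point. The other points form the singular set $\Sigma$.

\begin{theorem}\label{thm3}
For every $K\ge1$ there is $\varepsilon=\varepsilon(d,K)\in(0,1)$ with the following property. Let $u$ be a weak solution of \eqref{NS} in $Q_1$ satisfying Assumption \ref{as} $(K)$, and let $R\in(0,1)$.

(i) There is $\rho_0>0$ such that, for $z_0\in Q_R$ and $0<r\le\rho\le\rho_0$, the set $\Sigma\cap Q_R\cap Q_\rho(z_0)$ can be covered by $N(d,K)(\rho/r)^{d-2-\varepsilon}$ parabolic cylinders of radius $r$. In particular, $\Sigma\cap Q_R$ has parabolic upper Minkowski dimension at most $d-2-\varepsilon$. Its projection to the time axis has upper Minkowski dimension at most $(d-2-\varepsilon)/2$.

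(ii) If $n\ge0$ and $0<q<(4+\varepsilon)/(n+1)$, then $|D^nu|^q$ is integrable on $Q_R\setminus\Sigma$. For $n\le3$, these derivatives are the weak derivatives of $u$ in $Q_R$.
\end{theorem}

Let us compare these results with earlier work. For suitable weak solutions of \eqref{NS} in dimension three, Seregin \cite{Se06} showed that a bound on one of $A$, $E$, and the scaled $L_3$-norm gives a bound on the others. This is a standard definition of a Type I singularity; see also \cite{AB}. Seregin and Zhou \cite{SZ} derived the same bounds from $u\in L_\infty(\dot B^{-1}_{\infty,\infty})$. These results take the local energy inequality as a hypothesis. In Theorem \ref{thm1} it is a conclusion, and no norm of $u$ at a fixed time is assumed to obey a critical bound.

Caffarelli, Kohn, and Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution in dimension three has zero one-dimensional parabolic Hausdorff measure. For a logarithmic refinement see \cite{LR24}, and for $d=4$ see \cite{DG}. Under the stronger hypothesis $u\in L_\infty(L_3^w)$, there are finitely many singular points at each time \cite{CWY}, and Barker \cite{Ba} obtained higher integrability. Here $L_q^w$ is the weak Lebesgue space. Theorem \ref{thm3} lowers the exponent $d-2$ under Assumption \ref{as} alone. It also covers $d\ge5$, where the energy class does not embed into $L_3$ and the argument of \cite{CKN} does not apply.

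Our application concerns the whole space. By a \emph{critical space} we mean a Banach space $X$ of vector fields, continuously embedded in $\mathcal D'(\bR^{d+1})^d$, whose norm is invariant under space-time translations and under $U\mapsto\lambda U(\lambda^2t,\lambda x)$. Examples are $L_\infty(BMO^{-1})$, $L_\infty(\dot B^{-1}_{\infty,\infty})$, the weak Serrin spaces $L_s^w(L_q^w)$ with $2/s+d/q=1$ and $d\le q\le\infty$, and all scale invariant parabolic or mixed Morrey spaces with exponents at least one.

\begin{corollary}\label{cor}
Let $T<\infty$, and let $u$ be a weak solution of \eqref{NS} in $(0,T]\times\bR^d$. Suppose that $u$ is the restriction of an element of some critical space.

(i) After modification on a null set of times, $u\in C([0,T];L_2)$ and
\[
\norm{u(t)}_{L_2}^2+2\int_0^t\norm{Du(s)}_{L_2}^2\,ds=\norm{u(0)}_{L_2}^2,\quad 0\le t\le T.
\]

(ii) The singular set of $u$ in $(0,T]\times\bR^d$ has parabolic Hausdorff dimension strictly less than $d-2$.

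(iii) If $d=3$ and $u$ is axially symmetric, then the singular set is empty.
\end{corollary}

Lions \cite{Li} proved the energy equality for weak solutions in $L_4$. It therefore holds in $L_\infty(\dot B^{-1}_{\infty,\infty})$, by the refined Sobolev inequality of \cite{GMO}. Critical spaces that are weaker in time are harder to treat. Leslie and Shvydkoy \cite{LS} handled the Type I rate at a first blow-up time, and Cheskidov and Luo \cite{CL} handled a range of weak-in-time Onsager spaces. Part (i) covers all critical spaces at once, including $L_2^w(L_\infty)$, with no condition on the set of singular times. Part (iii) rests on a theorem of Seregin \cite{Se20}; for earlier results in particular critical spaces see \cite{KNSS,LZ,SZ}.

\begin{remark}
We do not settle whether every weak solution satisfies the energy equality. Cheskidov, Dai, and Palasek \cite[Conjecture 1.5]{CDP26} conjecture that, on the torus, a nonzero weak solution can start from rest. Corollary \ref{cor} shows that such a solution in $\bR^d$ would lie in no critical space. The requirement $Du\in L_2$ cannot simply be dropped from our results: the same authors construct in \cite{CDP25} distributional solutions that leave a smooth solution at the Type I rate.
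\end{remark}

\begin{remark}
Estimate \eqref{L4} is false for general vector fields. For any smooth compactly supported $v$, the field $\cos(\lambda t)v(x)$ satisfies Assumption \ref{as} $(1)$ with $\chi\equiv1$ once $\lambda$ is large. Concentrating $v$ with $\norm{v}_{L_2}=1$ then violates \eqref{L4}.
\end{remark}

We close with an outline of the proofs. The main step is the pointwise inequality
\begin{equation}\label{idea}
|u|^2\le N(d)\delta\,\cM(|u|^2)+N\cM(|Du|)+\text{lower order terms},
\end{equation}
where $\cM$ is a maximal operator and $\delta$ is as small as we wish. We obtain it by optimizing over a scale, as in Hedberg's method \cite{He}. The new point is to compare $u$ with its average over a box of width $r$ and of much shorter duration $(\delta r/K)^2$. Assumption \ref{as} still bounds this average. The equation bounds the change of $u$ over so short a time, and the nonlinear term enters with a small factor however large $K$ is. Absorbing that term gives $u\in L_4$. This justifies a Caccioppoli inequality without pressure, for which we use a test function of the type introduced by Jin \cite{Ji}. The two estimates together give Theorem \ref{thm1}. Theorem \ref{thm3} follows from an $\epsilon$-regularity lemma and a hole-filling argument in the spirit of Gehring \cite{Ge}. The passage to arbitrary critical spaces is the space-time form of Meyer's observation \cite{Me} on the maximality of $\dot B^{-1}_{\infty,\infty}$.

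Section \ref{sec2} contains the estimates for spatial averages and the Caccioppoli inequality. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec3}, and Theorem \ref{thm3} in Section \ref{sec4}. Corollary \ref{cor} is proved in Section \ref{sec5}.

\section{Preliminary estimates}\label{sec2}

Throughout this section, $u$ is a weak solution of \eqref{eq} in $Q_1$. We write $I_\Omega$ for the indicator of $\Omega$ and $\Delta^{-1}$ for the Newtonian potential. The matrix $(D_jv_i-D_iv_j)$ is denoted by $\nabla\times v$.

\subsection{Estimates of spatial averages}
Fix a nonnegative radial function $\varphi\in C_0^\infty(B_1)$ with unit integral. Put $\varphi_r=r^{-d}\varphi(\cdot/r)$ and $u^{(r)}=\varphi_r*u$, the convolution being in $x$. Let $\cM_x$ and $\cM_t$ be the Hardy--Littlewood maximal operators in $x$ and in $t$, and let $\cM=\cM_t\cM_x$. The operator $\cM$ is monotone, sublinear, and bounded on $L_q(\bR^{d+1})$ for $q>1$. Also, $\cM_xf\le\cM f$ a.e. Recall that, for a.e.\ $(t,x)$ and every $r$ with $B_r(x)\subset B_1$,
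\begin{equation}\label{poin}
\fint_{B_r(x)}|u(t,y)-u(t,x)|\,dy\le N(d)\,r\,\cM_x(I_{B_r(x)}|Du|)(t,x).
\end{equation}

Let $\cN$ be the null set of times that are not Lebesgue points of $t\mapsto u(t,\cdot)\in L_2(B_1)$. For a bounded measurable $c=c(t)\in\bR^d$, put
\[
F^c_{ik}=u_i(u_k-c_k)-a_{ij}D_ju_k .
\]
Since $\Div u=0$, for $t_1,t_2\notin\cN$ and divergence-free $\phi\in C_0^\infty(B_1)^d$ we have
\begin{equation}\label{weak}
\int_{B_1}\big(u(t_2,\cdot)-u(t_1,\cdot)\big)\cdot\phi\,dx=\int_{t_1}^{t_2}\int_{B_1}F^c_{ik}D_i\phi_k\,dx\,dt .
\end{equation}
The first lemma shows that the pressure does not act on the difference of two averages.

\begin{lemma}\label{lem-time}
Let $0<r\le R$ and $B_R(x)\subset B_1$, and set $g(t)=u^{(r)}(t,x)-u^{(R)}(t,x)$. For $t_1<t_2$ outside $\cN$,
\[
|g(t_2)-g(t_1)|\le N(d)\int_{t_1}^{t_2}\int_{B_R(x)}\frac{|F^c(t,y)|}{(r+|x-y|)^{d+1}}\,dy\,dt .
\]
\end{lemma}

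\begin{proof}
Let $\psi=\Delta^{-1}(\varphi_r-\varphi_R)$. By Newton's theorem, $\psi\in C_0^\infty(B_R)$ and $|D^3\psi(y)|\le N(r+|y|)^{-d-1}$. The field $\phi=(\Delta\psi\,e_k-\nabla D_k\psi)(\cdot-x)$ is divergence-free, and $\int u\cdot\phi=g_k$ because $\Div u=0$. The claim now follows from \eqref{weak}.
\end{proof}

\begin{lemma}\label{lem-diff}
Let $z=(t,x)$ with $t\notin\cN$, let $Q_{2r}(z)\subset Q_1$, and let $\sigma\in(0,1]$. Set $E=E(z,2r)$ and $U=r\esup_{t-r^2<s<t}|u^{(2r)}(s,x)|$. Then
\[
r|u^{(r)}(z)-u^{(2r)}(z)|\le N(d,\nu)\big[(\sigma^{-1/2}+\sigma^{1/2}U)E^{1/2}+E\big].
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem-time} with $R=2r$ and $c(s)=u^{(2r)}(s,x)$. Let $b(s)^2=[|Du|^2]_{B_{2r}(x)}(s)$ and $J=(t-\sigma r^2,t)$. By the Poincar\'e inequality, for a.e.\ $s\in J$,
\[
|g|\le Nrb,\qquad \fint_{B_{2r}(x)}|F^c|\,dy\le N(r^2b^2+Ub+b).
\]
Comparing $g(t)$ with its average over $J$, we get
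\[
r|g(t)|\le N\sigma^{-1}\int_Jb\,ds+N\int_J(r^2b^2+Ub+b)\,ds .
\]
It remains to note that $r^2\int_Jb^2\le NE$ and $\int_Jb\le N\sigma^{1/2}E^{1/2}$.
\end{proof}

\begin{lemma}\label{lem-sup}
Let $0<R<R'<1$ and $0<r_*\le1-R'$. Suppose that $E(z,r)\le M$ for all $z\in Q_{R'}$ and $r\le r_*$. Then
\[
r|u^{(r)}(t,x)|\le N(d,\nu,M)\quad\text{for }(t,x)\in Q_R,\ t\notin\cN,
\]
provided that $r$ is below a threshold depending only on $d,R,R',r_*$, and $\norm{u}_{L_{\infty,2}(Q_1)}$.
\end{lemma}

\begin{proof}
Let $\bar r=\min\{r_*,(R'-R)/2\}$. Take any $r_0\in(\bar r/2,\bar r]$ and put
\[
r_k=2^{-k}r_0,\qquad U_k=r_k\sup\{|u^{(r_k)}(t,x)|:(t,x)\in Q_{R+2r_k},\ t\notin\cN\}.
\]
Lemma \ref{lem-diff} with $r=r_{k+1}$ gives
\[
U_{k+1}\le\big(\tfrac12+N\sigma^{1/2}M^{1/2}\big)U_k+N\big(\sigma^{-1/2}M^{1/2}+M\big).
\]
Choose $\sigma$ so that the coefficient of $U_k$ is at most $3/4$. Then $U_k\le(3/4)^kU_0+N(d,\nu,M)$. Moreover, $U_0\le N\bar r^{1-d/2}\norm{u}_{L_{\infty,2}(Q_1)}$, and every $r\le\bar r$ is of the form $r_k$. This proves the lemma.
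\end{proof}

\subsection{A Caccioppoli inequality without pressure}

\begin{lemma}\label{lem-cac}
Suppose that \eqref{ell} holds and $u\in L_4(Q_1)$. Let $c(t)$ be bounded and measurable, and let $w=u-c$. Then
\begin{align*}
&\esup_{-1/4<t<0}\int_{B_{1/4}}|u-u^{(1/4)}|^2\,dx+\int_{Q_{1/2}}|Du|^2\,dx\,dt\\
&\qquad\le N(d,\nu)\norm{w}_{L_2(Q_1)}\Big(\norm{Du}_{L_2(Q_1)}+\norm{w}_{L_2(Q_1)}+\norm{|u||w|}_{L_2(Q_1)}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Take $\eta\in C_0^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. For $v\in W^1_2(B_1)^d$, define
\[
\Psi[v]=\Delta^{-1}(\eta\nabla\times v),\qquad (Pv)_i=D_j(\eta\Psi_{ij}[v]).
\]
The field $Pv\in W_2^1$ has compact support in $B_1$. It is divergence-free because $\Psi[v]$ is skew-symmetric. Integration by parts shows that
\begin{equation}\label{sym}
\int\tilde v\cdot Pv\,dx=\frac12\int_{\bR^d}D\Psi_{ij}[\tilde v]\cdot D\Psi_{ij}[v]\,dx .
\end{equation}
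Write $\Psi=\Psi[u]=\Psi[w]$. With $f_{ij}=w_iD_j\eta-w_jD_i\eta$, we have $\eta\nabla\times w=\nabla\times(\eta w)-f$. Hence, at a.e.\ time,
\begin{equation}\label{psi}
\norm{\Psi}_{L_2(B_1)}+\norm{D\Psi}_{L_2(\bR^d)}\le N\norm{w}_{L_2(B_1)} .
\end{equation}
Since $\Div w=0$, the same identity gives $Pu=\eta^2w+g$, where
\[
g_i=\Psi_{ij}D_j\eta-\eta D_i\Delta^{-1}(w\cdot\nabla\eta)-\eta D_j\Delta^{-1}f_{ij},\qquad \norm{Dg}_{L_2}\le N\norm{w}_{L_2(B_1)} .
\]

As $u\in L_4$, we have $F^c\in L_2(Q_1)$. Thus \eqref{weak} extends to compactly supported divergence-free $\phi\in W_2^1$. We mollify \eqref{weak} in time, test it with $P$ applied to the mollified solution, use \eqref{sym}, and pass to the limit. This yields, in the sense of distributions in $t$,
\[
\frac14\frac d{dt}\int_{\bR^d}|D\Psi|^2\,dx=\int F^c_{ik}D_i(\eta^2w_k+g_k)\,dx .
\]
For a.e.\ $t$ we have $u\in L_4(B_1)$ and $|w|^2\in W^1_{4/3}(B_1)$, so
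\[
\int u_iw_kD_i(\eta^2w_k)\,dx=\frac12\int|w|^2\,u\cdot\nabla(\eta^2)\,dx .
\]
Together with \eqref{ell}, this gives
\[
\frac14\frac d{dt}\int_{\bR^d}|D\Psi|^2+\nu\int\eta^2|Du|^2\le N\norm{w}_{L_2(B_1)}\big(\norm{Du}_{L_2(B_1)}+\norm{|u||w|}_{L_2(B_1)}\big).
\]
We multiply by a cut-off function in time, integrate, and use \eqref{psi}. Both $\int_{Q_{1/2}}|Du|^2$ and $\esup_{-1/4<t<0}\int|D\Psi|^2$ are then bounded as required.

Finally, let $v_i=D_j\Psi_{ij}$. In $B_{1/2}$ we have $\Delta v=\Delta u$. By the mean value property, $u-u^{(1/4)}=v-v^{(1/4)}$ in $B_{1/4}$. The $L_2$-norm of the last function is at most $N\norm{D\Psi}_{L_2(\bR^d)}$.
\end{proof}

\section{Type I estimates and proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

We begin with the precise form of \eqref{idea}. In the next two lemmas, $u$ is a weak solution in $Q_1$ satisfying Assumption \ref{as} $(K)$. Of the two conditions in \eqref{ell}, these lemmas use only $|a_{ij}|\le\nu^{-1}$. Constants denoted by $N_0$ depend only on $d$.

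\begin{lemma}\label{lem-key}
Let $\delta\in(0,1/2]$ and $R\le R_0$, and let $\Omega\subset Q_1$ be a cylinder. Put $m(t)=\int I_\Omega|u|^2(t,y)\,dy$. At a.e.\ point $z=(t,x)$ with $Q_{2R}(z)\subset\Omega$,
\[
|u|^2\le N_0\delta\,\cM(I_\Omega|u|^2)+N_0R^{-d}\cM_tm+N\cM(I_\Omega|Du|)+NR^{-1}|u|,
\]
where $N=N(d,\nu,K,\delta)$.
\end{lemma}

\begin{proof}
Let $0<r\le R$ and $\rho=\delta r/K\le r/2$. Take $z'=(t',x')\in Q_\rho(z)$ with $t,t'\notin\cN$. By \eqref{poin} on $B_{2r}(x)$,
\begin{equation}\label{k1}
|u(z)-u^{(r)}(t,x')|\le N_0\,r\,\cM(I_\Omega|Du|)(z).
\end{equation}
Next, $B_R(x')\subset B_{2R}(x)$ and $r+|x'-y|\ge(r+|x-y|)/2$. Splitting into dyadic shells around $x$, we find for $s\in(t',t)$ that
\[
\int_{B_R(x')}\frac{|F(s,y)|}{(r+|x'-y|)^{d+1}}\,dy\le\frac{N_0}r\,\cM_x(I_\Omega|F|)(s,x).
\]
Also $|u^{(R)}(s,x')|^2\le N_0R^{-d}m(s)$ for $s=t,t'$. Lemma \ref{lem-time} with $c=0$ therefore gives
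\begin{equation}\label{k2}
|u^{(r)}(t,x')-u^{(r)}(z')|\le N_0\frac{\rho^2}r\cM(I_\Omega|F|)(z)+N_0R^{-d/2}\big(m(t)^{1/2}+m(t')^{1/2}\big).
\end{equation}
Lastly, by Fubini's theorem and Assumption \ref{as},
\begin{equation}\label{k3}
|\langle u^{(r)}\rangle_{z,\rho}|=\Big|\int\varphi_r(y)\langle u\rangle_{(t,x+y),\rho}\,dy\Big|\le\frac K\rho=\frac{K^2}{\delta r}.
\end{equation}

We average \eqref{k1} and \eqref{k2} over $z'\in Q_\rho(z)$ with the weight $\chi$, and add \eqref{k3}. Outside a null set that does not depend on $r$, we obtain
\[
|u(z)|\le\frac{K^2}{\delta r}+rG+N_0\big(R^{-d}\cM_tm(t)\big)^{1/2}\quad\text{for all } r\in(0,R],
\]
where
\[
G=N_0\delta^2K^{-2}\cM(I_\Omega|u|^2)(z)+N(d,\nu)\cM(I_\Omega|Du|)(z).
\]
The choice $r=\min\{R,K(\delta G)^{-1/2}\}$ gives $|u(z)|\le a+b$, with
\[
a=2K(G/\delta)^{1/2}+N_0\big(R^{-d}\cM_tm(t)\big)^{1/2},\qquad b=K^2/(\delta R).
\]
Hence $|u(z)|^2\le a^2+2b|u(z)|$. In $K^2G/\delta$, the coefficient of $\cM(I_\Omega|u|^2)$ is $N_0\delta$. The lemma follows.
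\end{proof}

We do not know in advance that $u\in L_4$, so the first term on the right cannot be absorbed directly. We iterate the pointwise inequality instead.

\begin{lemma}\label{lem-L4}
Estimate \eqref{L4} holds.
\end{lemma}

\begin{proof}
Let $S$ be the expression in brackets in \eqref{L4}. Put
\[
s_k=2^{-k}\min\{R_0,(1-R)/4\},\qquad \rho_0=R,\qquad \rho_{k+1}=\rho_k+2s_k,
\]
and $f_k=I_{Q_{\rho_k}}|u|^2$. Then $\rho_k<1$, and $Q_{2s_k}(z)\subset Q_{\rho_{k+1}}$ for $z\in Q_{\rho_k}$. Lemma \ref{lem-key} with radius $s_k$ and $\Omega=Q_{\rho_{k+1}}$ gives
\[
f_k\le g_k+N_0\delta\,\cM f_{k+1},\qquad \norm{g_k}_{L_2(\bR^{d+1})}\le N2^{dk}S .
\]
Here $g_k\ge0$ vanishes outside $Q_1$, and we used $\norm{m}_{L_2(\bR)}\le\norm{u}_{L_{\infty,2}(Q_1)}\norm{u}_{L_2(Q_1)}$. By monotonicity and sublinearity,
\[
f_0\le\sum_{k=0}^{n-1}(N_0\delta)^k\cM^kg_k+(N_0\delta)^n\cM^nf_n .
\]
By the parabolic Sobolev embedding, the functions $f_n$ are bounded in $L_{1+2/d}$. Choose $\delta=\delta(d)$ so small that $N_0\delta\cM$ has norm at most $2^{-d-1}$ on both $L_{1+2/d}$ and $L_2$. The last term then tends to zero in $L_{1+2/d}$. The series converges in $L_2$ to a function of norm at most $NS$. Thus $\norm{f_0}_{L_2}\le NS$.
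\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (i) is Lemma \ref{lem-L4}.

For (ii), let $R'=(1+R)/2$ and $r_1=\min\{R_0,(1-R')/2\}$. Fix $z_0\in Q_{R'}$ and drop it from the notation. By (i), $E(r_1)+H(r_1)$ is bounded uniformly in $z_0$. Let $r\le r_1$ and $\theta\in(0,1/2]$. Apply Lemma \ref{lem-key} with $\Omega=Q_r(z_0)$ and radius $r/4$, square the result, and integrate over $Q_{\theta r}(z_0)$. The term containing $m$ is independent of $x$, so it contributes at most
\[
N_0r^{-2d}(\theta r)^d\int m^2\,dt\le N_0\theta^d\int_{Q_r(z_0)}|u|^4\,dx\,dt .
\]
By the maximal function theorem, we arrive at
\[
H(\theta r)\le N_0(\delta^2\theta^{2-d}+\theta^2)H(r)+N\theta^{2-d}\big(E(r)+H(r)^{1/2}\big).
\]
We fix first $\theta$ and then $\delta$, both depending only on $d$, so that
\begin{equation}\label{it1}
H(\theta r)\le\tfrac14H(r)+N_1\big(E(r)+H(r)^{1/2}\big),\qquad N_1=N_1(d,\nu,K)\ge1 .
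\end{equation}
On the other hand, Lemma \ref{lem-cac} with $c=0$, rescaled to $Q_r(z_0)$, gives
\begin{equation}\label{it2}
E(\theta r)\le NH(r)^{1/4}\big(E(r)^{1/2}+H(r)^{1/4}+H(r)^{1/2}\big).
\end{equation}
Let $Y=H+4N_1E$. From \eqref{it1} and \eqref{it2},
\[
Y(\theta r)\le\tfrac14Y(r)+N(1+Y(r))^{3/4}\le\tfrac12Y(r)+N(d,\nu,K).
\]
Hence $Y(\theta^kr_1)\le2^{-k}Y(r_1)+N$. It follows that $E(z_0,r)+H(z_0,r)\le N(d,\nu,K)$ for all $z_0\in Q_{R'}$ and all $r$ below a threshold with the stated dependence.

Lemma \ref{lem-sup} now gives $|u^{(r)}|\le N/r$ a.e.\ in $Q_{(R+R')/2}$ for small $r$. Lemma \ref{lem-cac}, rescaled to $Q_{4r}(z_0)$, bounds $r^2[|u-u^{(r)}|^2]_{B_r(x_0)}(t)$ by $N$ for a.e.\ $t\in(t_0-r^2,t_0)$. These two facts give the bound on $A$.

For (iii), let a subscript $\tau$ denote mollification in space and time. Then
\[
\partial_t\tfrac12|u_\tau|^2+D_i\big((F_{ik})_\tau(u_k)_\tau+p_\tau(u_i)_\tau\big)=(F_{ik})_\tau D_i(u_k)_\tau .
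\]
Locally $u\in L_4$ and $F\in L_2$, so we may let $\tau\to0$ in every term. The identity $u_iu_kD_iu_k=\Div(\frac12|u|^2u)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1}, rescaled to slightly smaller cylinders, (a) for any one admissible $\chi$ implies (d), (e), and (f). Clearly, each of (d) and (e) implies (a) for every $\chi$. If (f) is locally bounded, then Lemma \ref{lem-sup} bounds $r|u^{(r)}|$, and the Poincar\'e inequality bounds $r^2(|u-u^{(r)}|^2)_{Q_r(z_0)}$. So (f) implies (a).

It remains to treat (b) and (c). The energy estimate for \eqref{stream} gives $Dd_{ij}\in L_{\infty,2}(Q_1)$. At a fixed time, comparison with harmonic functions gives, for concentric balls with $\rho\le r$,
\[
\int_{B_\rho(x_0)}|Dd_{ij}|^2\le N(\rho/r)^d\int_{B_r(x_0)}|Dd_{ij}|^2+N\int_{B_r(x_0)}|u|^2 .
\]
If (e) is locally bounded, iteration yields $\int_{B_r(x_0)}|Dd_{ij}|^2\le Nr^{d-2}$, and (c) follows from the Poincar\'e inequality. By the John--Nirenberg inequality, (c) implies (b).

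Finally, as in \cite{DP}, the function $h_j=u_j+D_id_{ij}$ is harmonic in $x$ and belongs to $L_{\infty,2}(Q_1)$. It is therefore bounded in each $Q_R$, $R<1$. For smooth compactly supported $\chi$, an integration by parts gives
\[
r|\langle u\rangle_{z_0,r}|\le N\sum_{i,j}\big(|d_{ij}-[d_{ij}]_{B_r(x_0)}|\big)_{Q_r(z_0)}+r\norm{h}_{L_\infty(Q_r(z_0))} .
\]
Thus (b) implies (a).
\end{proof}

\section{Partial regularity and proof of Theorem \ref{thm3}}\label{sec4}

We need Serrin's interior regularity theorem \cite{Serrin}, in the quantitative form that its proof provides.

\begin{theorem}\label{serrin}
Let $u$ be a weak solution of \eqref{NS} in $Q_1$ with $u\in L_q(Q_1)$ for some $q>d+2$. Then, for each $n\ge0$, the norm $\norm{D^nu}_{L_\infty(Q_{1/2})}$ is bounded in terms of $d$, $n$, $q$, $\norm{u}_{L_q(Q_1)}$, $\norm{u}_{L_{\infty,2}(Q_1)}$, and $\norm{Du}_{L_2(Q_1)}$.
\end{theorem}

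The next lemma is an $\epsilon$-regularity criterion at one scale, valid in every dimension.

\begin{lemma}\label{lem-eps}
Let $u$ be a weak solution of \eqref{NS} in $Q_1$ such that
\begin{equation}\label{typeI}
A(z,r)+E(z,r)+H(z,r)\le M\quad\text{whenever } Q_r(z)\subset Q_1 .
\end{equation}
There is $\epsilon_0=\epsilon_0(d,M)>0$ such that, if $(|u|^2)_{Q_1}\le\epsilon_0$, then $|D^nu|\le N(d,M,n)$ a.e.\ in $Q_{1/8}$ for every $n\ge0$.
\end{lemma}

\begin{proof}
Here $N$ depends only on $d$ and $M$, and a subscript indicates a further dependence. For a fixed center $z_0$, write
\[
e(r)=E(z_0,r)^{1/2},\qquad G(r)=r\big(|u-[u]_{B_r(x_0)}|^2\big)^{1/2}_{Q_r(z_0)} .
\]

\emph{Step 1: a Caccioppoli inequality for the oscillation.} Let $Q_{2r}(z_0)\subset Q_1$, $c=[u]_{B_r(x_0)}$, and $w=u-c$. By \eqref{typeI}, $|c|\le N/r$, and $|u^{(\rho)}|\le N/\rho$ in $Q_r(z_0)$ for $\rho\le r$. Put $f=\cM_x(I_{B_{2r}(x_0)}|Du|)$. By \eqref{poin} and the Poincar\'e inequality, a.e.\ in $Q_r(z_0)$ we have
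\[
|w|\le Nrf\qquad\text{and}\qquad |w|\le N\rho f+N/\rho\quad\text{for all }\rho\le r .
\]
Use the first bound if $f\le r^{-2}$, and the second with $\rho=f^{-1/2}$ otherwise. In both cases $|w|^2\le Nf$. Therefore
\begin{equation}\label{w4}
r^2(|w|^2)_{Q_r(z_0)}+r^4(|w|^4)_{Q_r(z_0)}\le Ne(2r)^2 .
\end{equation}
Since $|u||w|\le|w|^2+N|w|/r$, Lemma \ref{lem-cac} gives $e(r/2)^2\le NG(r)e(2r)$. Hence
\begin{equation}\label{s1}
e(r/2)\le\tfrac18e(2r)+NG(r).
\end{equation}

\emph{Step 2: comparison with the Stokes system.} Define $q\in(1,2)$ by $1/q=1/2+1/(d+3)$. We claim that, if $Q_r(z_0)\subset Q_1$ and $0<\theta\le1/2$, then
\begin{equation}\label{s2}
G(\theta r)\le N\theta e(r)+N_\theta\,e(r)^{2/q}.
\end{equation}
After translation and scaling, $z_0=0$ and $r=1$. Let $c=[u]_{B_{1/2}}$ and $w=u-c$. Fix $\rho=\rho(d,M)\le1/4$ with $\rho|c|\le1$, and put
\[
X(t)=\int_0^tc(s)\,ds,\qquad \tilde w(t,x)=w(t,x+X(t)).
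\]
Note that $|X(t)|\le|t|^{1/2}$ for $|t|\le\rho^2$. By \eqref{w4},
\[
\int_{Q_\rho}\big(|\tilde w|^2+|\tilde w|^4\big)\,dx\,dt\le Ne(1)^2 .
\]
The change of variables removes the drift $c$ from the vorticity equation, so
\[
(\partial_t-\Delta)\nabla\times\tilde w=-\nabla\times\Div(\tilde w\otimes\tilde w)\quad\text{in }Q_\rho .
\]
With $\mathbb P$ the Leray projection on $\bR^d$, define
\[
v(t)=-\mathbb P\int_{-1}^te^{(t-s)\Delta}\Div\big(I_{Q_\rho}\tilde w\otimes\tilde w\big)(s)\,ds .
\]
The gradient of the heat kernel belongs to $L_\ell((0,1)\times\bR^d)$ for $\ell=(d+3)/(d+2)$. By Young's inequality, and since $2<2q<4$,
\[
\norm{v}_{L_2((-1,0)\times\bR^d)}\le N\norm{\tilde w}^2_{L_{2q}(Q_\rho)}\le Ne(1)^{2/q}.
\]

The field $h=\tilde w-v$ is divergence-free, and $\nabla\times h$ solves the heat equation in $Q_\rho$. Thus the spatial derivatives of $\nabla\times h$ up to order two are bounded in $Q_{3\rho/4}$ by $N\norm{h}_{L_2(Q_\rho)}$. Interior estimates for $\Delta h_i=D_j(\nabla\times h)_{ij}$ at each time then give
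\[
\int_{-\rho^2/4}^0\norm{Dh(t,\cdot)}^2_{L_\infty(B_{\rho/2})}\,dt\le N\norm{h}^2_{L_2(Q_\rho)} .
\]
If $\theta\le\rho/4$ and $|t|\le\theta^2$, then $B_\theta\subset X(t)+B_{2\theta}$. Hence
\[
G(\theta)^2\le N\theta^{-d}\int_{Q_{2\theta}}|\tilde w-h(t,0)|^2\,dx\,dt\le N\theta^2\norm{h}_{L_2(Q_\rho)}^2+N\theta^{-d}\norm{v}_{L_2(Q_\rho)}^2 .
\]
This proves \eqref{s2} for $\theta\le\rho/4$. For larger $\theta$ it follows from the Poincar\'e inequality.

\emph{Step 3: decay.} Let $Q_r(z_0)\subset Q_1$ and $e_k=e(4^{-k}r)$. By \eqref{s1} and \eqref{s2},
\[
e_{k+1}\le\tfrac18e_k+N4^{-k}e_0+N_ke_0^{2/q},\qquad\text{and so}\qquad e_k\le N4^{-k}e_0+N_ke_0^{2/q}.
\]
Let $\gamma=1-1/(d+2)$. Since $2/q>1$, we can fix $k$ large and then $\epsilon_1>0$ small so that $e_0\le\epsilon_1$ implies $e_k\le4^{-\gamma k}e_0$. Repeating this step, we see that
\begin{equation}\label{s3}
e(r)\le\epsilon_1\quad\Longrightarrow\quad e(\rho)\le N(\rho/r)^\gamma\ \text{ for all }\rho\le r .
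\end{equation}

\emph{Step 4: conclusion.} Lemma \ref{lem-cac} with $c=0$ and \eqref{typeI} give $E(0,1/2)\le N\epsilon_0^{1/2}$. If $\epsilon_0$ is small, then \eqref{s3} applies with $r=1/4$ at every $z_0\in Q_{1/4}$. Lemma \ref{lem-diff} with $\sigma=1$ now yields $|u^{(r)}-u^{(2r)}|\le Nr^{\gamma-1}$ in $Q_{1/4}$ for $r\le1/8$. Summing over dyadic scales, we get $|u^{(r)}|\le Nr^{\gamma-1}$ for $r\le1/4$.

Let $f=1+\cM_x(I_{Q_1}|Du|)$. By \eqref{poin}, $|u|\le Nrf+Nr^{\gamma-1}$ a.e.\ in $Q_{1/4}$. Taking $r=\frac14f^{-1/(2-\gamma)}$, we obtain $|u|\le Nf^{1/(d+3)}$. Thus $\norm{u}_{L_{2d+6}(Q_{1/4})}\le N$, and Theorem \ref{serrin} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We divide the half-space $\{t\le0\}$ into dyadic parabolic boxes
\[
P=(t_P-\ell^2,t_P]\times\big(x_P+[0,\ell)^d\big),\qquad \ell=2^{-k},\quad t_P\in\ell^2\mathbb Z,\quad x_P\in\ell\mathbb Z^d .
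\]
Put $L=16d$ and $P^*=Q_{L\ell}(t_P,x_P)$. Then $P\subset Q_{L\ell/8}(t_P,x_P)$, and $P'\subset P$ implies $(P')^*\subset P^*$. For fixed $\ell$, the cylinders $P^*$ have overlap at most $N(d)$. Call $P$ \emph{bad} if
\[
(L\ell)^2(|u|^2)_{P^*}>\epsilon_0(d,M),
\]
where $M=M(d,K)$ is the constant in Theorem \ref{thm1} (ii).

Let $P_0$ be a box of side $\ell_0$ whose closure meets $\overline{Q_R}$. Apply Theorem \ref{thm1} with $(1+R)/2$ in place of $R$. If $\ell_0$ is small enough, then $A+E+H\le M$ on all subcylinders of $P_0^*$. Let $\ell_j=2^{-j}\ell_0$. Let $\cB_j$ be the family of boxes $P\subset P_0$ of side $\ell_j$ such that every dyadic box between $P$ and $P_0$, these two included, is bad. By Lemma \ref{lem-eps},
\begin{equation}\label{good}
|D^nu|\le N(d,K,n)\,\ell_j^{-n-1}\quad\text{a.e.\ in } P_0\setminus\bigcup_{P\in\cB_j}P .
\end{equation}

We estimate the number $n_j$ of boxes in $\cB_j$. The sets $S_j=\bigcup_{P\in\cB_j}P^*$ decrease with $j$. Put $\mu_j=\int_{S_j}|u|^4$. Below, all constants, including those implicit in $\simeq$, depend only on $d$ and $K$. For $P\in\cB_j$, the definition of a bad box, H\"older's inequality, and the bound $H\le M$ give
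\[
\int_{P^*}|u|^2\simeq\ell_j^d,\qquad \int_{P^*}|u|^4\simeq\ell_j^{d-2}.
\]
By the bounded overlap,
\begin{equation}\label{comp}
\mu_j\simeq n_j\ell_j^{d-2},\qquad \int_{S_j}|u|^2\simeq\ell_j^2\mu_j,\qquad |S_j|\le N\ell_j^4\mu_j .
\end{equation}
Since $\mu_{j+k}\le\mu_j$, we can fix $k=k(d,K)$ such that $\int_{S_{j+k}}|u|^2\le\frac12\int_{S_j}|u|^2$ for all $j$. Then
\[
\ell_j^2\mu_j\le N\int_{S_j\setminus S_{j+k}}|u|^2\le N|S_j|^{1/2}(\mu_j-\mu_{j+k})^{1/2}\le N\ell_j^2\mu_j^{1/2}(\mu_j-\mu_{j+k})^{1/2}.
\]
Thus $\mu_{j+k}\le(1-1/N)\mu_j$. It follows that $\mu_j\le N2^{-\varepsilon j}\mu_0$ for some $\varepsilon=\varepsilon(d,K)\in(0,1)$. By \eqref{comp} and $n_0\le1$,
\begin{equation}\label{count}
n_j\le N2^{j(d-2-\varepsilon)} .
\end{equation}

To prove (i), choose $\ell_0$ comparable to $\rho$ and $\ell_j$ comparable to $r$. At most $N(d)$ boxes $P_0$ have closures meeting $Q_R\cap Q_\rho(z_0)$. By \eqref{good}, every singular point in this set lies in the closure of a box from one of the corresponding families $\cB_j$. Each such closure is covered by $N(d)$ cylinders of radius $r$. The covering bound now follows from \eqref{count}, and the bounds on the dimensions follow from it.

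For (ii), note that $\Sigma$ has measure zero by (i). From \eqref{good} and \eqref{count},
\[
\int_{P_0\setminus\Sigma}|D^nu|^q\,dx\,dt\le N\ell_0^{d+2-(n+1)q}\sum_{j\ge0}2^{j((n+1)q-4-\varepsilon)},
\]
with $N=N(d,K,n,q)$. The series converges when $(n+1)q<4+\varepsilon$. For $n\le3$ we may take $q=1$. By (i), almost every line parallel to a spatial coordinate axis misses $\Sigma$. Integration by parts along these lines identifies $D^nu$ with the weak derivative.
\end{proof}

\section{Solutions in critical spaces and proof of Corollary \ref{cor}}\label{sec5}

For the axially symmetric case we use the following result of Seregin \cite{Se20}. A suitable weak solution is a weak solution with a pressure $p\in L_{3/2}$ for which the local energy inequality holds.

\begin{theorem}\label{seregin}
Let $d=3$, and let $(u,p)$ be an axially symmetric suitable weak solution of \eqref{NS} in $Q_1$, with the axis passing through the origin. If $\limsup_{r\to0}E(0,r)<\infty$, then $u$ is bounded in $Q_r$ for some $r>0$.
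\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling we may assume that $T=2$. Let $u$ be the restriction of $U\in X$. For a fixed $\zeta\in C_0^\infty(\bR^{d+1})$, the continuity of the embedding and the invariance of the norm give
\begin{equation}\label{crit}
\big|\big\langle rU(t_0+r^2\,\cdot,x_0+r\,\cdot),\zeta\big\rangle\big|\le N(X,\zeta)\norm{U}_X\quad\text{for all } z_0\text{ and } r>0 .
\end{equation}
Take $\zeta=\chi/|Q_1|$ with $\chi$ smooth and compactly supported. We see that Assumption \ref{as} holds, with the same $K$ and $R_0$, in every translate of $Q_1$ contained in $(0,2]\times\bR^d$. Part (ii) follows from Theorem \ref{thm3}, applied after scaling on countably many cylinders.

To prove (i), cover $(1,2]\times\bR^d$ by translates of $Q_{1/2}$. Choose them so that the corresponding translates of $Q_1$ lie in $(0,2]\times\bR^d$ and have bounded overlap. Squaring \eqref{L4} and summing, we get $u\in L_4((1,2)\times\bR^d)$.

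The field $-u(2-t,x)$ solves \eqref{eq} with $a_{ij}=-\delta_{ij}$. It satisfies Assumption \ref{as} by \eqref{crit}, with $\zeta$ reflected in time. Lemma \ref{lem-L4} does not use ellipticity, so the same argument gives $u\in L_4((0,1)\times\bR^d)$.

Consequently $F\in L_2((0,2)\times\bR^d)$. Thus $u_t\in L_2(0,2;V')$, where $V$ is the space of divergence-free fields in $W_2^1(\bR^d)^d$. As in \cite{Li}, it follows that $u\in C([0,2];L_2)$ and
\[
\frac12\frac d{dt}\norm{u}_{L_2}^2=\int F_{ik}D_iu_k\,dx=-\norm{Du}_{L_2}^2 .
\]
This proves (i).

For (iii), the pressure $p=-\Delta^{-1}D_{ij}(u_iu_j)$ belongs to $L_2((0,2)\times\bR^3)$. By Theorem \ref{thm1}, $(u,p)$ is suitable and its scaled energies are locally bounded. A singular point off the axis would produce a circle of singular points, which contradicts (ii).

Let $z_0$ lie on the axis. By Theorem \ref{seregin}, $u$ is bounded in some $Q_r(z_0)$. Hence $\rho^2(|u|^2)_{Q_\rho(z_0)}<\epsilon_0$ for a small $\rho$. If $t_0<2$, this strict inequality persists when $t_0$ is increased slightly. In either case, Lemma \ref{lem-eps} shows that $z_0$ is regular.
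\end{proof}

\end{document}
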